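\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Om}{\Omega}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\me}[3]{\langle #1|#2|#3\rangle}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
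\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\title{Hall-Littlewood polynomials and the dual Procesi bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\cU$ and $\cP$ be the tautological and Procesi bundles on the Hilbert
scheme of $n$ points in the plane. For every symmetric function $f$, we
compute the $S_n$-equivariant Euler characteristic of $\cP^*\otimes f(\cU)$
in terms of partially symmetric Hall-Littlewood polynomials. The formula
has no signs when $f$ is Schur positive, and its $S_n$-invariant part is a
formula of Carlsson. We then prove Haiman's conjecture that
$\cP^*\otimes\cU^{\otimes l}$ has no higher cohomology. It follows that
$\Delta_{s_\lambda}e_n$ is Schur positive, as conjectured by Bergeron,
Garsia, Haiman and Tesler, and that for $n\geq 2$ the Schur functor of $\cU$
with highest weight $\lambda\in\Z^n$ is acyclic exactly when
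$\lambda_n\geq -1$.
\end{abstract}

\section{Introduction}

Let $H_n$ be the Hilbert scheme of $n$ points in $\C^2$, with the torus
action for which the two coordinate functions have weights $q$ and $t$.
It carries the tautological bundle $\cU$ of rank $n$, and the Procesi
bundle $\cP$ of rank $n!$. The latter is the direct image of the structure
sheaf of the isospectral Hilbert scheme, which is the reduced fiber product
of $H_n$ and $(\C^2)^n$ over the symmetric power. Haiman \cite{H1} proved
that this scheme is normal and Gorenstein, and that
\begin{equation}
\label{dual}
\cP^{S_n}=\cO,\qquad
\cP^*\cong \cP\otimes(\det\cU)^{-1}\otimes\mathrm{sgn}.
\end{equation}

A symmetric function $f$ determines a $K$-theory class $f(\cU)$, by
sending $s_\lambda$ to the Schur functor $\bS_\lambda\cU$. We study the
bigraded Frobenius character
\[F_n(f)=\sum_i(-1)^i\Frob H^i\bigl(H_n,\cP^*\otimes f(\cU)\bigr),\]
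a symmetric function of degree $n$ in an alphabet $Y$. It is determined by
its Hall inner products $\langle F_n(f),h_\alpha\rangle$, which are the
Euler characteristics of the invariants of the Young subgroups $S_\alpha$.
For $\alpha=(n)$ this is the Euler characteristic of $f(\cU)$, for which
Carlsson \cite{C} found a positive formula using Hall-Littlewood
polynomials. Our first result gives the whole character.

\begin{thma}
For every symmetric function $f$ and every composition $\alpha$ of $n$,
\[\langle F_n(f),h_\alpha\rangle=\sum_{\mu\leq\nu}
t^{|\mu|}q^{d_{\mu\nu}}\,b_\nu(q)^{-1}f_{\nu\mu}(q).\]
\end{thma}
\noindent
The indices $\mu,\nu$ label a Hall-Littlewood basis of the
$S_\alpha$-invariant polynomials in $n$ variables, and $f_{\nu\mu}$ is the
matrix of multiplication by $f$ in that basis. The exponent $d_{\mu\nu}$ is
an explicit integer, and $b_\nu$ is a product of factors $1-q^j$; see
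theorem \ref{formula}. Every summand has nonnegative coefficients when $f$
is Schur positive. The case $\alpha=(n)$ is, term by term, the main theorem
of \cite{C}.

The positivity in \cite{C} is explained by Haiman's theorem \cite{H2} that
$\cP\otimes\cU^{\otimes l}$ has no higher cohomology. That theorem does not
explain the positivity of theorem A, because of the inverse determinant in
\eqref{dual}. The stronger statement that is needed was conjectured by
Haiman at the end of section 3 of \cite{H2}, and it is our second result.

\begin{thmb}
We have $H^i(H_n,\cP^*\otimes\cU^{\otimes l})=0$ for all $i>0$ and
$l\geq 0$.
\end{thmb}
\noindent
So for $f=s_\lambda$, theorem A is the character of the space of sections.
As Haiman observed, theorem B implies Conjecture V of Bergeron, Garsia,
Haiman and Tesler \cite{BGHT}, that \emph{$\Delta_{s_\lambda}e_n$ is Schur
positive for all $\lambda$ and $n$} (corollary \ref{schurpos}). It also
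settles the range of the vanishing: for $n\geq2$ and a dominant weight
$\lambda\in\Z^n$, the bundle $\bS_\lambda\cU$ is acyclic if and only if
$\lambda_n\geq-1$, and the same holds for $\cP\otimes\bS_\lambda\cU$
(corollary \ref{range}). A second Procesi factor cannot be added, since
$\cP^*\otimes\cP\otimes\cU$ has higher cohomology for every $n\geq 6$
(proposition \ref{counter}).

To our knowledge both conjectures were open. The positivity of
$\Delta_{s_\lambda}e_n$ was known when $\lambda$ has $n$ rows \cite{H2},
at $t=0$ \cite{HRS}, and in the cases covered by the Delta and extended
Delta theorems \cite{DM,BHMPS2}. Those theorems also give finite
combinatorial formulas, and we do not obtain such a formula for general
$\lambda$. Other conjectures of \cite{BGHT}, about the operator $\nabla$,
were recently proved in \cite{QZ,GKQZ}. On the geometric side, Scala
\cite{S} and Krug \cite{K} studied tautological bundles under the derived
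McKay correspondence, and Krug's results contain the vanishing for
$\cP^*\otimes\Lambda^k\cU$. Boixeda Alvarez, Hameister and Ma \cite{BHM}
consider $\cP^*$ tensored with a different family of sheaves, which we do
not treat. When $f$ is a power of $e_n$, the series $\omega F_n(f)$ is a
specialization of the one for which Carlsson and Mellit \cite{CM} found a
positive formula.

The proof of theorem A follows the plan of \cite{C}, which is to expand a
contour integral in $t$ and read it in a Hall-Littlewood basis with
parameter $q$. The integrals are of the kind used in \cite{Ne,BC}. The
vertex operators of \cite{C} are replaced by a trace over a Hecke algebra
module. The use of nonsymmetric Hall-Littlewood polynomials and their
Cauchy kernel, and their relation with LLT polynomials, are taken from
\cite{GH,BHMPS1}. The proof of theorem B is independent of theorem A. It
starts from Ginzburg's theorem on the isospectral commuting variety
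\cite{Gi}, and estimates local cohomology by weights, in the manner of
Teleman \cite{T} and Halpern-Leistner \cite{HL}. The inverse determinant
is a boundary case for that method, in which the local cohomology does not
vanish. We remove the unstable locus one step of a flag at a time, and
find that each step contributes a smaller instance of the same problem,
in exactly the degree needed for an induction.

\section{Contour integrals}

We use plethystic brackets, and set
\[\Om[A]=\sum_{k\geq0}h_k[A],\quad M=(1-q)(1-t),\quad
(q)_k=\prod_{j=1}^k(1-q^j).\]
A bar inverts the variables of an alphabet, $\CT$ denotes the constant
term, and $\epsilon_I$ is the indicator vector of a set $I$. We identify
the cell in row $i$ and column $j$ of a partition with $t^{i-1}q^{j-1}$,
and put $B_\mu=\sum_{c\in\mu}c$. The operator $\Delta_f$ acts on the
modified Macdonald polynomials by $\Delta_f\Ht_\mu=f[B_\mu]\Ht_\mu$.

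The following facts are standard \cite{H2,H3}. We have
\begin{equation}
\label{mac}
\Ht_\mu[1-u]=\prod_{c\in\mu}(1-uc),\qquad
\sum_{|\mu|=n}\frac{\Ht_\mu[Y]\Ht_\mu[Y']}{w_\mu}=e_n[YY'/M],
\end{equation}
where $w_\mu=\prod(q^a-t^{l+1})(t^l-q^{a+1})$ is the product over the cells
of $\mu$, with arms $a$ and legs $l$. The fibers of $\cP$ and $\cU$ at the
fixed point $\mu$ have characters $\Ht_\mu$ and $B_\mu$, and localization
together with \eqref{dual} gives
\begin{equation}
\label{loc}
\omega F_n(f)=\sum_{|\mu|=n}\frac{f[B_\mu]\,\Ht_\mu[Y]}{w_\mu}.
\end{equation}
Since $\Ht_\mu[1]=1$, it follows that
\begin{equation}
\label{gen}
\sum_{n\geq0}F_n(f)=\bigl(\Delta_f\,\Om[YY'/M]\bigr)\big|_{Y'=1},
\end{equation}
with $\Delta_f$ acting on $Y'$. Define $G_n(f)$, of degree $n$ in $Y$, by
\begin{equation}
\label{FG}
\sum_{n\geq0}F_n(f)=\Om[Y/M]\sum_{n\geq0}G_n(f).
\end{equation}

A composition $\alpha=(\alpha_1,\dots,\alpha_r)$, with zero parts allowed,
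cuts $\{1,\dots,n\}$ into consecutive blocks, and cuts the alphabet
$X=x_1+\cdots+x_n$ into $X_1,\dots,X_r$. Write $i\sim j$ if $i<j$ are in the
same block, and $i\prec j$ if $i$ is in an earlier block than $j$. Let
\[\Xi_\alpha=\prod_{i\sim j}(1-x_i/x_j)\prod_{i\prec j}
\frac{1-x_i/x_j}{1-qx_i/x_j},\]
\[K_\alpha(Z,X)=\prod_a\Om[Z_a\overline{X}_a]
\prod_{a<b}\Om[(1-q)Z_a\overline{X}_b],\]
where $\Xi_\alpha$ is expanded in the ratios $x_i/x_j$ with $i<j$.
Finally, let $\rho_f$ be the part of degree zero in
$f[X]\prod_i(x_i-1)^{-1}$, expanded in negative powers of the $x_i$. It is
a symmetric Laurent polynomial.

\begin{prop}
\label{contour}
As power series in $t$,
\[\langle G_n(f)[(1-q)Y],h_\alpha\rangle
=t^{\sum_a\binom{\alpha_a}{2}}\CT\ \rho_f\,\Xi_\alpha\,K_\alpha(tX,X).\]
\end{prop}

\begin{proof}
Fix $\mu$ and $k$, choose $L>|\mu|+k$, and put $u_i=t^{i-1}q^{\mu_i}$ for
$1\leq i\leq L$. Let $\widetilde P_\mu$ be the Macdonald polynomial with
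parameters $(q,t^{-1})$, scaled to have value $1$ at
$(1,t^{-1},\dots,t^{1-L})$. The Pieri rule \cite[VI.(6.7)]{Mac} reads
\[e_k\widetilde P_\mu=t^{-\binom k2-k(L-k)}\sum_{|I|=k}\
\prod_{i\in I,\,j\notin I}\frac{u_i-tu_j}{u_i-u_j}\
\widetilde P_{\mu+\epsilon_I},\]
where the coefficient is zero unless $\mu+\epsilon_I$ is a partition. By
definition $\widetilde P_\mu[Y/(t-1)]$ is a multiple of $\Ht_\mu$, and by
\eqref{mac} it equals $\Ht_\mu/\prod_{c\in\mu}t^{1-L}(t^L-c)$. Therefore
\begin{equation}
\label{pieri}
h_k\Bigl[\frac{Y}{1-t}\Bigr]\Ht_\mu
=t^{\binom k2}\sum_{|I|=k}c_I\,\Ht_{\mu+\epsilon_I},\qquad
c_I=\prod_{i\in I}\Bigl(\frac1{u_i-t^L}
\prod_{j\notin I}\frac{u_i-tu_j}{u_i-u_j}\Bigr).
\end{equation}

Define an operator on symmetric functions, using $X=x_1+\cdots+x_k$, by
\[(\cD_kg)[Z]=\frac{t^{\binom k2}}{(t)_k}\CT_X\
g[Z+X]\,\frac{\Om[(1-MZ)\overline X]}{x_1\cdots x_k}
\prod_{i<j}\frac{1-x_i/x_j}{1-tx_i/x_j}.\]
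We evaluate it at $Z=B_\mu$, for which $1-MZ=t^L+(1-t)\sum_ju_j$. Take
generic $|q|,|t|<1$, and integrate over the circles $|x_i|=2$ in the order
$x_1,x_2,\dots$. Suppose that the earlier variables have been specialized
to zeros and to the distinct values $u_j$, $j\in J$. In the next variable
$x$ we then integrate a function holomorphic in the disc against
\[\phi_J(x)\frac{dx}{2\pi ix},\qquad
\phi_J(x)=\frac1{x-t^L}\prod_{j\notin J}\frac{x-tu_j}{x-u_j}.\]
If $j>\ell(\mu)+1$ and $j-1\notin J$, there is no pole at $u_j=tu_{j-1}$.
So $L$ never enters $J$, and there is no pole at $t^L=tu_L$. Thus $x$ is
specialized either to a new $u_j$, or to zero, where
$\phi_J(0)=-t^{-|J|}$.

Consider the terms in which $s$ variables are sent to zero. Summing over
their positions gives the factor
$(-1)^st^{-s(k-s)}(t)_k/((t)_s(t)_{k-s})$. Summing over the orders in which
the others can run through $\{u_i:i\in I\}$ gives $(t)_{k-s}\,c_I$, by the
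identity \cite[III.(1.4)]{Mac}
\begin{equation}
\label{sym}
\sum_{\sigma\in S_k}\sigma\prod_{i<j}\frac{x_i-tx_j}{x_i-x_j}
=\frac{(t)_k}{(1-t)^k}.
\end{equation}
Hence
\[(\cD_kg)[B_\mu]=\sum_{s=0}^k\frac{(-1)^st^{\binom s2}}{(t)_s}\
t^{\binom{k-s}2}\sum_{|I|=k-s}c_I\,g[B_{\mu+\epsilon_I}].\]
The first factor is $h_s[-1/(1-t)]$. By \eqref{pieri}, the right side is
obtained by expanding $h_k[(Y-1)/(1-t)]\,\Ht_\mu$ in the basis
$\Ht_\lambda$, and replacing each $\Ht_\lambda$ by $g[B_\lambda]$.
Iterating, we get
\[\sum_\alpha y^\alpha(\cD_{\alpha_1}\cdots\cD_{\alpha_r}f)[0]
=\Bigl(\Delta_f\,\Om\Bigl[\frac{Y(Y'-1)}{1-t}\Bigr]\Bigr)\Big|_{Y'=1}
=\sum_nG_n(f)[(1-q)Y],\]
where $Y=y_1+\cdots+y_r$, and the last step uses \eqref{gen} and \eqref{FG}.

It remains to write $(\cD_{\alpha_1}\cdots\cD_{\alpha_r}f)[0]$ as a single
constant term. The integrand is the product of $\rho_f$, the factors
$\Om[-MX_a\overline X_b]$ for $a<b$, and one factor for each block. By
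\eqref{sym}, in a block $X_a$ of size $k$ the expressions
\[\frac1{(t)_k}\prod_{i<j}\frac{1-x_i/x_j}{1-tx_i/x_j},\qquad
\Om[tX_a\overline X_a]\prod_{i<j}(1-x_i/x_j)\]
have the same symmetrization. Replacing the first by the second gives the
proposition.
\end{proof}

\section{Hall-Littlewood polynomials}

Let $R$ be the ring of Laurent polynomials in $x_1,\dots,x_n$ over $\Q(q)$,
and $R^+$ the subring of polynomials. The Demazure-Lusztig operators
\[T_i=q+\frac{x_{i+1}-qx_i}{x_{i+1}-x_i}(s_i-1)\]
satisfy the braid relations and $(T_i-q)(T_i+1)=0$. They define an action
of the Hecke algebra $\cH_n$, which commutes with multiplication by
symmetric functions. For $m\in\Z^n$, the nonsymmetric Hall-Littlewood
polynomial $E_m$ is determined by $E_m=x^m$ for weakly decreasing $m$, and
\begin{equation}
\label{TE}
T_iE_m=\begin{cases}E_{s_im}&m_i>m_{i+1},\\ qE_m&m_i=m_{i+1}.\end{cases}
\end{equation}
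The sorted exponents of $E_m-x^m$ are strictly below that of $x^m$ in
dominance order. So the $E_m$ form a basis of $R$, and those with
$m\in\N^n$ form a basis of $R^+$. For an operator $g$, we write
$\me{p}{g}{m}$ for the coefficient of $E_p$ in $gE_m$. The notations
$m\leq p$ and $m<p$ mean that the inequality holds in every entry.

Fix a composition $\alpha$. Call $\mu\in\N^n$ an $\alpha$-partition if it
is weakly decreasing in each block, and set
\[P_\mu=\sum_{m\in S_\alpha\mu}E_m,\qquad
fP_\mu=\sum_\nu f_{\nu\mu}P_\nu.\]
The $P_\mu$ are a basis of the $S_\alpha$-invariant polynomials. For
$m\in\N^n$, let $b_m=\prod(q)_j$, where $j$ runs over the multiplicities of
all values, including zero, in all blocks of $m$. Let
$\ell(m)=\#\{i\sim j:m_i<m_j\}$. By \eqref{TE}, the symmetrizer satisfies
\begin{equation}
\label{symmetrizer}
\sum_{w\in S_\alpha}T_wE_m=q^{\ell(m)}(1-q)^{-n}b_\mu P_\mu,
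\qquad m\in S_\alpha\mu.
\end{equation}
For $\alpha=(n)$ the symmetrizer is the operator
$g\mapsto\sum_ww(g\prod_{i<j}\frac{x_i-qx_j}{x_i-x_j})$, so that $P_\mu$ is
the usual Hall-Littlewood polynomial of \cite[III.2]{Mac}.

We need two Pieri rules, of the type found in \cite{BHMPS1}. Put
\[c(m,I)=\#\{i<j:\ i\in I,\ j\notin I,\ m_j=m_i+1\},\]
and for $m\leq p$ put
\[D(m,p)=\sum_{i<j}\bigl(o_{ij}-\one(m_i<p_j\leq p_i)\bigr),\]
where $o_{ij}$ is the number of integers in $(m_i,p_i]\cap(m_j,p_j]$. If
$m<p$, the summand is the positive part of
\begin{equation}
\label{Dterm}
\min(p_i,p_j-1)-\max(m_i,m_j).
\end{equation}

\begin{lemma}
\label{rules}
We have
\begin{equation}
\label{erule}
e_kE_m=\sum_{|I|=k}q^{c(m,I)}E_{m+\epsilon_I},
\end{equation}
\begin{equation}
\label{hrule}
\prod_i(x_i-1)^{-1}\cdot E_p=\sum_{m<p}q^{D(m,p)}E_m.
\end{equation}
\end{lemma}

\begin{proof}
Let $m$ be weakly decreasing. Then $c(m,I)=0$, and
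$E_{m+\epsilon_I}=x^{m+\epsilon_I}$ because
$T_i(x_i^{a+1}x_{i+1}^a)=x_i^ax_{i+1}^{a+1}$. So \eqref{erule} holds. Now
suppose that it holds for some $m$ with $m_i>m_{i+1}$, and apply $T_i$.
The term of $I$ is sent to the term of $s_iI$ with the same coefficient,
except when $m_i=m_{i+1}+1$, $i\notin I$ and $i+1\in I$, in which case it
gains a factor $q$. This is also the only case in which $c(s_im,s_iI)$
differs from $c(m,I)$, and the difference is one. So \eqref{erule} holds
for $s_im$.

By \eqref{erule}, formula \eqref{hrule} is equivalent to
\[\sum_{I:\ m<p+\epsilon_I}(-1)^{n-|I|}\,
q^{c(p,I)+D(m,p+\epsilon_I)}=\delta_{mp}.\]
We may assume $m\leq p$. The condition on $I$ is that it contain every $i$
with $m_i=p_i$. If $m=p$ there is one term, equal to $1$. Otherwise, among
the indices with $m_k<p_k$ take those with $p_k$ maximal, and let $k$ be
the smallest of them. We claim that adding $k$ to $I$ does not change the
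exponent, so that the terms cancel in pairs.

Consider a pair $k<j$. If $m_j=p_j$, then $j\in I$, and the pair contributes
nothing to $c$ or $D$. If not, then $p_j\leq p_k$, so the pair contributes
nothing to $c$, and the minimum in \eqref{Dterm} is attained by $j$ whether
or not $k\in I$. Now consider a pair $i<k$. Adding $k$ raises its
contribution to $D$ by one exactly when $m_i<p_k\leq p_i+\one(i\in I)$, and
lowers its contribution to $c$ by one exactly when $i\in I$ and
$p_k=p_i+1$. By the choice of $k$, the inequality $m_i<p_k$ implies
$p_i<p_k$. So the two conditions agree.
\end{proof}

Let $\pi:R\to R^+$ be the projection which kills $E_m$ for $m\notin\N^n$.
It commutes with $\cH_n$. Say that $g$ is $\alpha$-antisymmetric if
$T_ig=-g$ whenever $i\sim i+1$. These are the elements $\delta g$, where
$g\in R$ is $S_\alpha$-invariant and $\delta=\prod_{i\sim j}(x_j-qx_i)$.

\begin{lemma}
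\label{trace}
The graded trace of $\pi\rho_f$ on the $\alpha$-antisymmetric part of
$R^+$, with degree recorded by $t$, is
$\langle G_n(f)[(1-q)Y],h_\alpha\rangle$.
\end{lemma}

\begin{proof}
Let $\Xi=\Xi_{(1^n)}$, and $(g,h)=\CT\,gh\,\Xi$. We have
$((T_i-q)g,h)=\CT\,(s_ig-g)h\,\Xi'$, where $\Xi'$ is the $s_i$-invariant
series obtained by omitting the factor $(i,i+1)$ from $\Xi$. So $T_i$ is
self-adjoint. It also preserves the polynomials in the $x_j^{-1}$. For such
a polynomial $h$, we claim that
\begin{equation}
\label{orth}
(E_m,h)=0\quad\text{if }m\notin\N^n.
\end{equation}
Indeed, self-adjointness reduces this to weakly decreasing $m$. Then
$m_n<0$, and $x^mh\,\Xi$ involves only negative powers of $x_n$.

For $S_\alpha$-invariant $g\in R$, define
$(\pi'g)(Z)=\CT_X\,g(X)\,\Xi_\alpha K_\alpha(Z,X)$. If $g$ is a polynomial,
then $\pi'g=g$. To see this, take the constant term in $X_1$ first. By the
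Cauchy identity and the orthogonality of Schur polynomials, this
substitutes $X_1=Z_1$ in $g\prod_{b>1}\Om[-(1-q)X_1\overline X_b]$. The
resulting factors cancel the remaining factors of $K_\alpha$ that involve
$Z_1$, and we continue with $X_2$. On the other hand, if $\pi(\delta g)=0$
then $\pi'g=0$, by \eqref{orth} and the identity
$\Xi_\alpha=\delta\,\Xi\prod_{i\sim j}x_j^{-1}$. Since $\pi$ preserves
antisymmetry, we conclude that $\pi(\delta g)=\delta\,\pi'g$ for all
invariant $g$.

Write $K_\alpha(Z,X)=\sum_ig_i(Z)k_i(X)$, where the $g_i$ are a homogeneous
basis of the invariant polynomials. The graded trace is
\[t^{\deg\delta}\sum_it^{\deg g_i}\CT\,\rho_fg_ik_i\,\Xi_\alpha
=t^{\deg\delta}\CT\,\rho_f\,\Xi_\alpha K_\alpha(tX,X),\]
and proposition \ref{contour} finishes the proof.
\end{proof}

\section{Proof of the formula}

Here is the precise form of theorem A.

\begin{thm}
\label{formula}
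For every symmetric function $f$ and composition $\alpha$ of $n$,
\begin{equation}
\label{maineq}
\langle F_n(f),h_\alpha\rangle
=\sum_{\mu\leq\nu}t^{|\mu|}q^{d_{\mu\nu}}b_\nu^{-1}f_{\nu\mu},
\end{equation}
where the sum is over pairs of $\alpha$-partitions,
\[d_{\mu\nu}=\sum_{c\geq1}\binom{\nu'_c-\mu'_c}{2}
-\#\{i\prec j:\ \mu_i<\nu_j\leq\nu_i\},\]
and $\mu'_c$ is the number of entries of $\mu$ that are at least $c$.
\end{thm}

For $\alpha=(n)$ there are no pairs $i\prec j$, and $d_{\mu\nu}$ is the
exponent $|\mu|+k_{\mu\nu}$ of \cite{C}, whose variables are $z_1=q$ and
$z_2=t$.

We have $f_{\nu\mu}=\sum_{m\in S_\alpha\mu}\me{\nu}{f}{m}$, which lies in
$\N[q]$ by \eqref{erule} when $f$ is a product of elementary symmetric
functions. The same is true for Schur positive $f$. Indeed, by
\eqref{erule}, the symmetric function
$\sum_\lambda\me{p}{s_\lambda}{m}s_{\lambda'}$ enumerates strictly
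increasing fillings $\theta$ of the columns $(m_i,p_i]$. The exponent of
$q$ counts the triples $i<j$, $c$ with
$\theta(j,c)<\theta(i,c)<\theta(j,c+1)$, where $(i,c)$ is a cell, and
entries below and above a column are $-\infty$ and $+\infty$. Up to an
additive constant this is the inversion statistic of the LLT polynomial of
these columns, which is Schur positive \cite{LT,HHLRU,GH}. We will not use
this remark in the proofs.

To pass from lemma \ref{trace} to the theorem, we must undo the
substitution $Y\mapsto(1-q)Y$. Call $m$ increasing if it is weakly
increasing in each block, and let $\kappa(m)=\#\{i\sim j:m_i=m_j\}$.

\begin{lemma}
\label{hecke}
We have
\[\langle G_n(f),h_\alpha\rangle
=\sum_{m\in\N^n\ \mathrm{increasing}}
t^{|m|}q^{\kappa(m)}b_m^{-1}\me{m}{\rho_f}{m}.\]
\end{lemma}

\begin{proof}
Let $V_\lambda$ be the simple $\cH_n$-modules, with $T_i=q$ on $V_{(n)}$,
and let $\theta_\lambda$ be the graded trace of $\pi\rho_f$ on the
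multiplicity space of $V_\lambda$ in $R^+$. The $\alpha$-antisymmetric part
of $V_\lambda$ has dimension $\langle s_{\lambda'},h_\alpha\rangle$. So
lemma \ref{trace} says that
$G_n(f)[(1-q)Y]=\sum\theta_\lambda s_{\lambda'}$. Restriction to the
parabolic subalgebra $\cH_\alpha$ obeys the Littlewood-Richardson rule,
and therefore
\begin{equation}
\label{weights}
\langle G_n(f),h_\alpha\rangle
=\sum_{\lambda^1,\dots,\lambda^r}\theta_{\lambda^1,\dots,\lambda^r}
\prod_as_{(\lambda^a)'}[1/(1-q)],
\end{equation}
where the traces are now taken on multiplicity spaces for $\cH_\alpha$.

The inverses $T_i^{-1}$ satisfy the Hecke relations with parameter
$q^{-1}$. Let $T'_w$ be the standard basis for these generators, and let
$\tau$ be the coefficient of the identity in this basis. Steinberg's
formula for the generic degrees \cite[\S10.5]{GP} expresses $\tau$ on
$\cH_k$ in terms of the irreducible characters:
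\[\tau=(1-q^{-1})^k\sum_\lambda s_\lambda[1/(1-q^{-1})]\,\chi_\lambda
=(1-q)^k\sum_\lambda s_{\lambda'}[1/(1-q)]\,\chi_\lambda.\]

Now $R^+$ is the direct sum of the modules $\cH_\alpha E_m$ for increasing
$m$. By \eqref{TE} we have $\cH_\alpha E_m\cong\cH_\alpha e$, where $e$ is
the symmetrizing idempotent of the stabilizer of $m$ in $S_\alpha$. Here
$E_{wm}$ corresponds to $T'_we$ for minimal coset representatives $w$. The
diagonal block of $\pi\rho_f$ on this summand is right multiplication by
\[a=\sum_w\me{wm}{\rho_f}{m}\,T'_we\in e\cH_\alpha e,\]
and its trace on each multiplicity space is the corresponding character of
$a$. So the summand contributes $t^{|m|}(1-q)^{-n}\tau(a)$ to
\eqref{weights}. Finally $\tau(a)=\me{m}{\rho_f}{m}\,\tau(e)$, and
$\tau(e)=(1-q)^nq^{\kappa(m)}b_m^{-1}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{formula}]
Lemma \ref{hecke} and \eqref{hrule} give
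\begin{equation}
\label{Gsum}
\langle G_n(f),h_\alpha\rangle=\sum_{m\ \mathrm{increasing}}
\frac{t^{|m|}}{b_m}\sum_{p>m}q^{D(m,p)+\kappa(m)}\me{p}{f}{m}.
\end{equation}
We claim that multiplying by $\Om[Y/M]$ has the effect of allowing
$p_i=m_i$:
\begin{equation}
\label{Fsum}
\langle F_n(f),h_\alpha\rangle=\sum_{m\ \mathrm{increasing}}
\frac{t^{|m|}}{b_m}\sum_{p\geq m}q^{D(m,p)+\kappa(m,p)}\me{p}{f}{m},
\end{equation}
where $\kappa(m,p)=\#\{i\sim j:m_i=m_j<p_j\}$.

Given $m\leq p$, let $J=\{i:m_i<p_i\}$, and write $m_J,p_J$ for the
subvectors indexed by $J$, with the induced blocks. Let $v$ be the number
of pairs $i<j$ with $i\in J$, $j\notin J$ and $m_i<m_j\leq p_i$. Applying
\eqref{erule} to products of the $e_k$, we find that
\[\me{p}{f}{m}=q^v\me{p_J}{f}{m_J}.\]
From the definitions we also have
\[D(m,p)=D(m_J,p_J)-v,\]
\[\kappa(m,p)=\kappa(m_J)+\#\{i\sim j:m_i=m_j,\ i\notin J,\ j\in J\}.\]
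Fix $m_J$, $p_J$ and the complementary vector $m_{J^c}$, with their blocks,
and sum over the ways to interleave them into an increasing vector. The
last count then produces the product of $q$-binomial coefficients
$b_m/(b_{m_J}b_{m_{J^c}})$. So the right side of \eqref{Fsum} is a sum
over decompositions $\alpha=\beta+\gamma$, of \eqref{Gsum} for $\beta$
times the sum of $t^{|m|}/b_m$ over the increasing vectors for $\gamma$.
The latter sum is $\prod_ah_{\gamma_a}[1/M]$, the coefficient of $y^\gamma$
in $\Om[Y/M]$. By \eqref{FG}, this proves \eqref{Fsum}.

Let $\mu,\nu$ be the $\alpha$-partitions in the orbits of $m,p$, so that
$\mu\leq\nu$. We claim that
\begin{equation}
\label{exponent}
D(m,p)+\kappa(m,p)=d_{\mu\nu}+\ell(p)-\ell(m).
\end{equation}
First, $\sum_{i<j}o_{ij}=\sum_c\binom{\nu'_c-\mu'_c}2$. Next,
\[-\one(m_i<p_j\leq p_i)=\one(p_j\leq m_i)-\one(p_j\leq p_i).\]
The sum of this over $i\prec j$ does not change when $m$ and $p$ are
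separately permuted by $S_\alpha$, and so it is the second term of
$d_{\mu\nu}$. For $i\sim j$ we have $m_i\leq m_j\leq p_j$, and adding the
contribution of $\kappa(m,p)$ gives
\[\one(m_i=m_j)-\one(p_j\leq p_i)=\one(p_i<p_j)-\one(m_i<m_j).\]
This proves \eqref{exponent}. Lastly, applying the symmetrizer
\eqref{symmetrizer} to $fE_m$ gives
\[b_\mu^{-1}\sum_{p\in S_\alpha\nu}q^{\ell(p)-\ell(m)}\me{p}{f}{m}
=b_\nu^{-1}f_{\nu\mu}.\]
Since $\me{p}{f}{m}=0$ unless $m\leq p$, this turns \eqref{Fsum} into
\eqref{maineq}.
\end{proof}

\section{Proof of the vanishing theorem}

By \eqref{dual}, theorem B is equivalent to the following statement.

\begin{thm}
\label{vanishing}
For all $l\geq0$ and $i>0$,
\[H^i\bigl(H_n,\cP\otimes(\det\cU)^{-1}\otimes\cU^{\otimes l}\bigr)=0.\]
\end{thm}

We begin with its consequences. The first deduction is Haiman's \cite{H2}.
Let $Z_n\subset H_n$ be the locus of subschemes supported at the origin.

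\begin{cor}
\label{schurpos}
For every partition $\lambda$, the bundle
$\cP\otimes(\det\cU)^{-1}\otimes\bS_\lambda\cU$ has no higher cohomology on
$Z_n$, and its sections there have Frobenius character
$\Delta_{s_\lambda}e_n$. In particular,
$\langle\Delta_{s_\lambda}e_n,s_\mu\rangle\in\N[q,t]$ for all $\mu$.
\end{cor}

\begin{proof}
Write $\cU=\cO\oplus\cU'$. By \cite[\S2]{H2}, the sheaf $\cO_{Z_n}$ has an
equivariant left resolution with terms
$\cU\otimes\Lambda^k(\cU'\oplus q\cO\oplus t\cO)$. These are sums of
summands of tensor powers of $\cU$, so the vanishing follows from theorem
\ref{vanishing}. The class of the resolution at $\mu$ is $MB_\mu\Pi_\mu$,
where $\Pi_\mu$ is the product of $1-c$ over the cells $c\neq1$. The
character is then given by \eqref{loc} and the standard expansion
$e_n=\sum_\mu MB_\mu\Pi_\mu\Ht_\mu/w_\mu$. The space of sections is
finite-dimensional because $Z_n$ is projective. No negative powers of $q$
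or $t$ occur, since none occur in any $F_n(f)$, by proposition
\ref{contour} and \eqref{FG}.
\end{proof}

\begin{cor}
\label{range}
Let $n\geq2$, and let $\lambda_1\geq\cdots\geq\lambda_n$ be integers. If
$\lambda_n\geq-1$, then $\cP\otimes\bS_\lambda\cU$ and $\bS_\lambda\cU$ have
no higher cohomology. If $\lambda_n\leq-2$, then both have nonzero $H^1$.
\end{cor}

\begin{proof}
Recall that $\cO$ is a summand of $\cP$. The first claim follows from the
theorem, since $\det\cU\otimes\bS_\lambda\cU$ is a summand of a tensor
power of $\cU$. For the second, let $C\cong\mathbb{P}^1$ be the fiber of
the Hilbert-Chow map $\sigma$ over a cycle with one double point and $n-2$
simple points. Then $\cU|_C=\cO^{n-1}\oplus\cO(1)$, so that
$\cO(\lambda_n)$ is a summand of $\bS_\lambda\cU|_C$. The nearby fibers have
dimension at most one, so the stalk of $R^1\sigma_*\bS_\lambda\cU$ surjects
onto $H^1(C,\bS_\lambda\cU)\neq0$. Since the target of $\sigma$ is affine,
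$H^1(H_n,\bS_\lambda\cU)\neq0$.
\end{proof}

One might hope to prove the theorem by showing that tensoring with $\cU$
preserves the class of bundles $E$ for which $\cP^*\otimes E$ is acyclic.
The bundle $E=\cP$ is in this class \cite{H2}, and it is a counterexample.

\begin{prop}
\label{counter}
For $n\geq6$, the bundle $\cP^*\otimes\cP\otimes\cU$ has nonzero cohomology
in some odd degree.
\end{prop}

\begin{proof}
By localization and \eqref{mac}, its Euler characteristic as a
representation of $S_n\times S_n$ is $\Delta_{e_1}h_n[YY'/M]$, with the
operator acting on $Y$. We use the vertex operator formula
$(1-M\Delta_{e_1})g=\CT_z\,g[Y+M/z]\,\Om[-zY]$ from \cite{BGHT}. It gives
\[\Delta_{e_1}h_n[YY'/M]
=\frac1M\sum_{k\geq1}(-1)^{k-1}e_k[Y]\,h_k[Y']\,h_{n-k}[YY'/M].\]
At $q=t=0$, the coefficient of $s_{(n-3,3)}[Y]\,s_{(n-4,2,2)}[Y']$ is the
sum of $(-1)^{n-|\zeta|-1}$ over the partitions $\zeta$ such that
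$(n-3,3)/\zeta$ is a vertical strip and $(n-4,2,2)/\zeta$ is a horizontal
strip. The only one is $\zeta=(n-4,2)$, so the coefficient is $-1$.
\end{proof}

We now set up the proof of the theorem. Let $V=\C^n$, $G=GL(V)$, and let
$B$ be the group of lower triangular matrices, with Lie algebra $\fb$ and
nilradical $\fn$. The commutator $\fb\times\fb\to\fn$ defines a
$B$-equivariant Koszul complex $\cK_n=\Lambda^\bullet\fn^*\otimes\cO$, in
nonpositive degrees. Let $\mathfrak X\subset\fg^2\times\C^{2n}$ be the
reduced variety of commuting pairs together with an ordering of their
joint spectrum, and let $\mathfrak X_{\mathrm{norm}}$ be its normalization.
We use the following result, which rests on the theory of Hodge modules.

\begin{thm}[Ginzburg's DG resolution \cite{Gi}]
\label{ginzburg}
The derived direct image of $\cK_n$ under $G\times_B\fb^2\to\fg^2$ is
concentrated in degree zero, where it is $G$-equivariantly isomorphic to
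the direct image of $\cO_{\mathfrak X_{\mathrm{norm}}}$.
\end{thm}

Let $V_k$ be the $B$-equivariant quotient of $V$ given by the first $k$
coordinates. Let $A_n^k$ be the open set of triples
$(\xi,\eta,v)\in\fb\times\fb\times V$ such that the image of $v$ generates
$V_k$ under $\xi$ and $\eta$. Then $A_n^0\supset\cdots\supset A_n^n$. Fix
$l$, and define
\[C_n^k=R\Gamma\bigl([A_n^k/B],\
\cK_n\otimes(\det V)^{-1}\otimes V^{\otimes l}\bigr),\qquad 0\leq k\leq n.\]

\begin{lemma}
\label{triangle}
For $1\leq k\leq n$ there is an exact triangle
\[C_n^{k-1}\longrightarrow C_n^k\longrightarrow
C_{n-1}^{k-1}\otimes\C[x,y]\longrightarrow C_n^{k-1}[1].\]
\end{lemma}

\begin{proof}
Let $\Sigma=A_n^{k-1}\setminus A_n^k$. We must show that the cohomology
with supports in $\Sigma$ is $C_{n-1}^{k-1}\otimes\C[x,y]$, shifted by
$[-1]$.

A triple in $A_n^{k-1}$ lies in $\Sigma$ exactly when the subspace of $V_k$
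generated by $v$ is the graph of a linear form $u\in V_{k-1}^*$. This
means that the entries of $(\xi,\eta,v)$ in row $k$, other than $\xi_{kk}$
and $\eta_{kk}$, are given by
\begin{equation}
\label{graph}
\bigl(u\bar\xi-\xi_{kk}u,\ u\bar\eta-\eta_{kk}u,\ u(\bar v)\bigr)
\in V_{k-1}^*\oplus V_{k-1}^*\oplus\C,
\end{equation}
where bars denote the induced data on $V_{k-1}$. The linear map sending
$u$ to \eqref{graph} is injective, because $\bar v$ is cyclic. So $\Sigma$
is a vector subbundle over the space of the remaining entries, and it is
smooth of codimension $k$.

Let $\Sigma'\subset\Sigma$ be the locus $u=0$, and let $B'\subset B$ be the
subgroup whose off-diagonal entries in row $k$ vanish. Since $B/B'$ is the
space of all such graphs, we have $\Sigma=B\times_{B'}\Sigma'$. Let
$V'\subset V$ be the $B'$-stable hyperplane $v_k=0$, and $L=V/V'$. On
$\Sigma'$ the normal bundle $\cN$ of $\Sigma$ fits into an exact sequence
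\begin{equation}
\label{normal}
0\to\fb/\fb'\to(\fb/\fb')^{\oplus2}\oplus L\to\cN\to0,
\end{equation}
so that $\det\cN=\det(\fb/\fb')\otimes L$. The local cohomology of $\cO$
along $\Sigma$ is a single sheaf in degree $k$, with an exhaustive
increasing filtration whose quotients are $\det\cN\otimes\Sym^j\cN$. So
the cohomology with supports is filtered by the complexes
$R\Gamma([\Sigma'/B'],\cF_j)[-k]$ for $j\geq0$, where
\[\cF_j=\cK_n\otimes(\det V)^{-1}\otimes V^{\otimes l}
\otimes\det\cN\otimes\Sym^j\cN.\]

Let $\gamma\cong\C^*\subset B'$ be the subgroup that scales the $k$th
basis vector. Its centralizer in $B'$ is $B''=B_{n-1}\times\gamma$, where
$B_{n-1}$ is the Borel subgroup of $GL(V')$. Its fixed locus in $\Sigma'$ is
$\Sigma''=A_{n-1}^{k-1}\times\C^2$, the last factor having coordinates
$\xi_{kk},\eta_{kk}$. Let $\fu\subset\fn$ be the space of matrices
supported in column $k$, which has $\gamma$-weight $-1$. Then
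\[B'=B''\ltimes\exp\fu,\qquad\Sigma'=\Sigma''\times\fu^2,\]
and the projection $\Sigma'\to\Sigma''$ is equivariant for $B'\to B''$.
The direct image along $[\Sigma'/B']\to[\Sigma''/B'']$ is computed by the
Chevalley-Eilenberg complex of $\fu$, with coefficients in the sections
along the fibers $\fu^2$. Both $\fu^*$ and the ideal of $\Sigma''$ have
strictly positive weights, and only weight zero contributes to equivariant
cohomology. Therefore, if $\cF$ is a bounded complex of equivariant bundles
on $\Sigma'$ whose terms have nonnegative weights along $\Sigma''$, then
\begin{equation}
\label{weightzero}
R\Gamma([\Sigma'/B'],\cF)
=R\Gamma\bigl([\Sigma''/B_{n-1}],(\cF|_{\Sigma''})^\gamma\bigr).
\end{equation}

We now compute the weights of $\cF_j$. On $\Sigma''$ the commutator takes
values in $\fn_{n-1}$, so that
\[\cK_n|_{\Sigma''}=\cK_{n-1}\otimes\Lambda^\bullet(\fb/\fb')^*
\otimes\Lambda^\bullet\fu^*,\]
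with zero differential on the last two factors. The space $(\fb/\fb')^*$
has dimension $k-1$ and weight $-1$. The line $(\det V)^{-1}$ has weight
$-1$. The weights of $V^{\otimes l}$ are nonnegative, with weight zero part
$(V')^{\otimes l}$. By \eqref{normal}, $\cN$ has rank $k$ and weight $1$.
So every weight of $\cF_j$ is at least
\[-(k-1)-1+k+j=j.\]
By \eqref{weightzero}, only $j=0$ contributes. The weight zero part of
$\cF_0|_{\Sigma''}$ is
\[\cK_{n-1}\otimes\det(\fb/\fb')^*[k-1]\otimes(\det V)^{-1}
\otimes(V')^{\otimes l}\otimes\det(\fb/\fb')\otimes L,\]
which equals $\cK_{n-1}\otimes(\det V')^{-1}\otimes(V')^{\otimes l}[k-1]$.
Its cohomology on $[\Sigma''/B_{n-1}]$ is $C_{n-1}^{k-1}\otimes\C[x,y]$,
shifted by $[k-1]$. Together with the shift $[-k]$, this is what we
required.
\end{proof}

\begin{proof}[Proof of theorem \ref{vanishing}]
By theorem \ref{ginzburg} and the reductivity of $G$, the complex
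\[C_n^0=\bigl(\C[\mathfrak X_{\mathrm{norm}}]\otimes\C[V]
\otimes(\det V)^{-1}\otimes V^{\otimes l}\bigr)^G\]
is concentrated in degree zero, and this is trivially true for $n=0$ as
well. By lemma \ref{triangle}, and induction first on $n$ and then on $k$,
every $C_n^k$ is concentrated in degree zero.

It remains to identify $C_n^n$. The triples $(\xi,\eta,v)\in\fg^2\times V$
with $[\xi,\eta]=0$ and $v$ cyclic form a principal $G$-bundle over $H_n$,
on which $V$ descends to $\cU$. The part of $\mathfrak X\times V$ lying
over these triples is the pullback of the isospectral Hilbert scheme. The
latter is normal \cite{H1}, so normalization does not change this open set.
Restricting theorem \ref{ginzburg} to the locus of cyclic vectors, we get
\[C_n^n=R\Gamma\bigl(H_n,\cP\otimes(\det\cU)^{-1}
\otimes\cU^{\otimes l}\bigr),\]
and the theorem follows.
\end{proof}

\end{document}
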